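\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\FE}{\mathfrak{E}}
\newcommand{\FU}{\mathfrak{U}}
\newcommand{\hn}{\hat{\mathfrak{n}}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\ee}{\mathrm{e}}
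\newcommand{\HO}{\mathrm{H}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\BPS}{\mathrm{BPS}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\Betti}{\mathrm{Betti}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\title[Affinized BPS Lie algebras of curves]{Affinized BPS Lie algebras of curves and $\chi$-independence of cohomological Hall algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe by generators and relations the cohomological Hall algebra (CoHA) shared by the Betti, de Rham and Dolbeault stacks of a curve of genus at least two. The generators are the cohomology classes of the smooth stacks of stable Higgs bundles of degree $-1$. The commutator of two generators is the leading term of an explicit integral of Chern classes. More generally, we compute in these terms the affinized BPS Lie algebra of all Higgs sheaves: its bracket is a polynomial in the difference of the slopes, whose coefficients are the homogeneous components of the same integral. It follows that the Hall product is $\chi$-independent, which is the absolute form of a conjecture of Hennecart. It also follows that the Betti CoHA, with its tautological classes, determines the brackets between Higgs bundles of arbitrary slopes.
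\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The cohomological Hall algebra of a curve}

Let $C$ be a smooth projective complex curve of genus $g\geq 2$. Local systems, connections and semistable Higgs bundles of degree zero on $C$ form three $2$-Calabi--Yau categories. The Borel--Moore homologies of their moduli stacks are algebras $\A^{\Betti}$, $\A^{\dR}$ and $\A^{\Dol}$ under the Hall product \cite{SS,KV,DHS,Hen}. Hennecart proved that nonabelian Hodge theory (NAHT) identifies them \cite[Corollary 1.9]{Hen}. There is thus a single algebra, and one would like to know what it is.

Davison, Hennecart and Schlegel Mejia \cite{DHS} showed that it contains the \emph{BPS Lie algebra} $\BPS$, which is free on the intersection cohomology of the character varieties. They also showed that it is isomorphic to $\Sym(\BPS\otimes\Q[u])$ as a vector space, where $u$ is the first Chern class of the determinant line bundle. This does not give the commutators of classes involving $u$.

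\begin{question}[{\cite[\S1.2.4]{Hen}}]\label{q:main}
Can one describe the full CoHA, or equivalently the affinized BPS Lie algebra $\BPS\otimes\Q[u]$, by generators and relations?
\end{question}

Davison, Hennecart, Kinjo, Schiffmann and Vasserot \cite{DHKSV} recently proved that $\BPS\otimes\Q[u]$ is indeed a Lie algebra, with the CoHA as its enveloping algebra. It is the slope zero part of a Lie algebra $\hn=\bigoplus\hn_{r,d}$, graded by rank and degree, whose enveloping algebra is dense in the CoHA of \emph{all} Higgs sheaves. They showed that for $r\geq1$ the space $\hn_{r,d}$ is spanned by tautological classes. They also reproved, with Hecke operators, the theorem of Kinjo and Koseki \cite{KK} that this vector space does not depend on $d$.

Less is known about the bracket. Hennecart and Jindal \cite{HJ} showed that for a fixed slope it degenerates to that of a current algebra. The undegenerated algebra has been computed for several categories with semidefinite Euler form: points on the plane \cite{Dav22} and on other surfaces \cite{MMSV}, cyclic quivers \cite{Jin}, and sheaves on Kleinian surfaces \cite{DPSSV}. The Euler form of a curve of genus $g\geq2$ is negative, and these results do not cover it.

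In this paper, we compute the bracket of $\hn$ for all ranks and degrees, in terms of the intersection theory of smooth Hitchin moduli spaces. In particular, we answer Question \ref{q:main} in these terms.

\subsection{Main results}

\subsubsection{Tautological classes}\label{sss:taut}
Let $\omega\in\HO^2(C)$ be the class of a point. We let $\BH$ be the free supercommutative algebra on symbols $p(t^n\gamma)$, linear in $\gamma\in\HO^*(C)$, with $2n+\deg\gamma>2$. This symbol has \emph{degree} $2n+\deg\gamma-2$ and \emph{weight} $n$. The weight of a homogeneous element $f$ is denoted $w(f)$. Given a stack $X$ and $c=\sum c_n$ with $c_n\in\HO^{2n}(X\times C)$, we define $f(c)\in\HO^*(X)$ by the substitution
\begin{equation}\label{eq:subst}
 p(t^n\gamma)\longmapsto n!\int_C c_n\,\gamma .
\end{equation}
We put $u=p(t\omega)$.

The stack $\FM^{\sst}_{r,-1}$ of semistable Higgs bundles of rank $r$ and degree $-1$ is the product of $\mathrm{B}\C^*$ with a smooth variety $\CM_r$. We let
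\[
 R_r\coloneqq\HO^*(\FM^{\sst}_{r,-1})\cong\HO^*(\CM_r)\otimes\Q[u].
\]
If $\CE$ is the universal bundle, the map $f\mapsto f(\ee^{\omega/r}\ch\CE)$ from $\BH$ to $R_r$ is surjective \cite{Mar}. The weight descends to a grading of $R_r$, by \cite{She} or by Proposition \ref{prop:ideal}. For $r\geq1$ and $d\in\Z$, we let
\[
 \gen{f}_{r,d}\coloneqq f(\ee^{-d\omega/r}\ch\CE)\cap\one_{r,d}\in\hn_{r,d},
\]
where $\one_{r,d}$ is the reduced virtual class of the stack of Higgs sheaves of rank $r$ and degree $d$.

\subsubsection{The residue bracket}
The torus $T=\C^*$ scales Higgs fields, and $\HO^*_T(\mathrm{pt})=\Q[\hbar]$. The fixed locus of $\CM_s$ is projective, so localisation defines $\int^T_{\CM_s}\colon\HO^*_T(\CM_s)\to\Q[\hbar^{\pm1}]$.

Let $r,s\geq1$. Let $\CF$ be an equivariant universal bundle on $\CM_s\times C$ and $\CE$ the universal bundle on $\FM^{\sst}_{r+s,-1}\times C$. With $N=s(r+s)$, we put
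\[
 P(\xi)=\sum_{i=0}^Nc_i(\CF^\vee\otimes\CE)\,\xi^{N-i},\qquad \Lambda(\xi)=\int_C\log\bigl(P(\xi)/\xi^N\bigr).
\]
We let $P_0$ be the restriction of $P$ to a point of $C$, and
\begin{equation}\label{eq:Omega}
 \Omega(\xi)=P_0(\xi)^{g-1}P_0(\xi+\hbar)^{g-1}\exp\Bigl(\int_0^\hbar\Lambda(\xi+x)\,dx\Bigr).
\end{equation}
This is a Laurent series in $\xi^{-1}$, and $\Res$ denotes the coefficient of $\xi^{-1}$. For $f,h\in\BH$, we define
\begin{equation}\label{eq:res}
 \{f,h\}_{r,s}\coloneqq\left[\int^T_{\CM_s}\Res\; f\bigl(\ch\CE-\ee^{-\xi}\ch\CF\bigr)\,h\bigl(\ee^{\omega/s-\xi}\ch\CF\bigr)\,\Omega(\xi)\right]_{\hbar=0}\in R_{r+s}.
\end{equation}
We will see that the integral lies in $\HO^*_T(\FM^{\sst}_{r+s,-1})$, so that one may set $\hbar=0$. If $f$ and $h$ are homogeneous for the weight, we let $\{f,h\}^{(k)}_{r,s}$ be the component of \eqref{eq:res} of weight
\[
 w(f)+w(h)+2(g-1)rs-1-k,
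\]
and we extend this definition bilinearly.

\subsubsection{Generators and relations}

\begin{theorem}[=Theorem \ref{thm:main}]\label{thm:mainintro}
For all $r\geq1$ and $d\in\Z$, the map $f\mapsto\gen{f}_{r,d}$ induces an isomorphism $R_r\cong\hn_{r,d}$. For all $r,s\geq1$ and $d,e\in\Z$,
\begin{equation}\label{eq:main}
 \bigl[\gen{f}_{r,d},\gen{h}_{s,e}\bigr]=\sum_{k\geq0}\Bigl(\frac{sd-re}{r}\Bigr)^k\Bigl\langle\{f,h\}^{(k)}_{r,s}\Bigr\rangle_{r+s,d+e}.
\end{equation}
\end{theorem}

The rank zero part of $\hn$ is known and is generated by $\hn_{0,1}$ \cite{MMSV}. Its action is given by Proposition \ref{prop:hecke}. Theorem \ref{thm:mainintro} therefore determines all of $\hn$, and hence the CoHA of all Higgs sheaves up to completion. In slope zero, it gives the following.

\begin{theorem}[$\subset$ Theorem \ref{thm:betti}]\label{thm:bettiintro}
Each of the algebras $\A^{\Betti}$, $\A^{\dR}$ and $\A^{\Dol}$ is presented by generators $\gen{f}_r$, linear in $f\in R_r$ for $r\geq1$, and relations
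\begin{equation}\label{eq:presentation}
 \gen{f}_r\gen{h}_s-(-1)^{\deg f\deg h}\gen{h}_s\gen{f}_r=\bigl\langle\{f,h\}^{(0)}_{r,s}\bigr\rangle_{r+s}.
\end{equation}
\end{theorem}

For $s=1$, the bracket \eqref{eq:res} reduces to an ordinary integral over the Jacobian (Proposition \ref{prop:rankone}). For example,
\[
 \bigl[\gen{u}_1,\gen{1}_1\bigr]=2g\,\gen{\beta^{g-1}}_2,
\]
where $\beta$ is Newstead's class. We deduce that the CoHA is \emph{not} the enveloping algebra of the current algebra of $\BPS$ (Corollary \ref{cor:notcurrent}).

\subsubsection{NAHT beyond slope zero}
Higgs bundles of nonzero degree, and extensions between bundles of different slopes, have no counterpart among local systems. The Betti CoHA nevertheless knows their brackets.

\begin{theorem}[$\subset$ Theorem \ref{thm:betti}]
The Lie algebra $\hn_+=\bigoplus_{r\geq1,\,d\in\Z}\hn_{r,d}$ can be reconstructed from $\A^{\Betti}$ and the action of tautological classes on it, by the recursion \eqref{eq:recursion}.
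\end{theorem}

\subsubsection{$\chi$-independence}
Let $\A^\mu$ be the CoHA of semistable Higgs bundles of slope $\mu$. For $r\geq1$ and $d\in\Z$, not necessarily coprime, let $\A(r,d)\subset\A^{d/r}$ be the subalgebra generated by the spaces $\hn_{lr,ld}$, $l\geq1$.

\begin{theorem}[$\subset$ Theorem \ref{thm:chi}]\label{thm:chiintro}
For any $d,d'\in\Z$, there is a canonical isomorphism of algebras $\A(r,d)\cong\A(r,d')$. It preserves the BPS Lie algebras and commutes with normalised tautological classes. In particular, every $\A^\mu$ is a subalgebra of $\A^{\Betti}$.
\end{theorem}

This is the $\chi$-independence of the algebra and module structures predicted in \cite[Conjectures 8.4 and 8.10]{Hen}, at the level of derived global sections. When $d$ and $d'$ are both prime to $r$, an isomorphism of algebras was obtained there by Galois conjugation. That method cannot change $\gcd(r,d)$.

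\subsubsection{Strategy}
Hecke operators are derivations of $\hn$. We show that two of them force the bracket of $\hn_{r,d}$ with $\hn_{s,e}$ to be a polynomial in $(d,e)$. The Leibniz rule for Hecke operators of length $m$ then becomes a polynomial identity in $m$, which we differentiate at $m=0$. We find that the bracket depends only on $d/r-e/s$, and that its coefficients have different weights. Hence \emph{one} pair of degrees with different slopes determines all the others. We choose $(d,e)=(0,-1)$, for which the Hall correspondence is a degeneracy locus over a product of smooth moduli spaces.

Several ingredients are not new. Theorem \ref{thm:input}, from \cite{DHKSV}, is used throughout. The formulas for Hecke operators in \S\ref{s:hecke} go back to \cite{Neg,MMSV,HMMS}, and the idea of interpolating these operators in their length is due to Hausel, Mellit, Minets and Schiffmann \cite{HMMS}. Work of Picovschi on such actions on BPS Lie algebras is announced in \cite{SV}, and may overlap with \S\ref{s:hecke}. The degeneracy locus computation is modelled on Markman's formula for the diagonal \cite{Mar}, and \eqref{eq:res} resembles the brackets of Joyce \cite{Joy}. The new steps are Theorem \ref{thm:poly} and the reduction to degrees $(0,-1)$.

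\subsection{More questions}

\subsubsection{Evaluation of the integrals}
Our presentation takes as its input the equivariant cohomology rings of the smooth varieties $\CM_r$, with their integrals. We do not give a presentation of these rings, and we do not evaluate \eqref{eq:res} in closed form for $s\geq2$. For equivariant integrals in rank two, see \cite{CHS}.

\subsubsection{The relative version}
The conjectures of \cite{Hen} are stated for mixed Hodge modules on the Hitchin base, and for the isomorphism of \cite{KK}. We prove the statement on global sections only, and we do not compare our isomorphism with that of \cite{KK}. It would be interesting to lift Theorem \ref{thm:poly} to the Hitchin base.

\subsection{Conventions and notations}
\begin{itemize}
 \item (Co)homology has rational coefficients. We write $K$ for the canonical bundle of $C$, and $\kappa=(2g-2)\omega$.
 \item Brackets are supercommutators. In identities that are multilinear in classes of $\HO^*(C)$, we compute as if these classes were even. The general case follows by taking coefficients in a Grassmann algebra.
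 \item The Euler form is even, and we do not twist the Hall product by a sign.
 \item $\mathbf{P}(V)$ is the bundle of lines in $V$.
\end{itemize}

\section{Higgs sheaves and their cohomological Hall algebra}

\subsection{The Hall product}
Let $\FM_{r,d}$ be the stack of Higgs sheaves of rank $r$ and degree $d$, and $\FM^{\sst}_{r,d}$ its semistable locus. These are the classical truncations of quasi-smooth derived stacks of sheaves on $S=\mathrm{T}^*C$. The derived stack of exact sequences $0\to F\to E\to Q\to0$ carries two maps
\[
 \gr=(Q,F),\qquad\ev=E.
\]
The first is quasi-smooth, of virtual dimension $2(g-1)\operatorname{rk}(Q)\operatorname{rk}(F)$, and the second is proper. The product of $\A=\bigoplus_{r,d}\HO^{\BM}_*(\FM_{r,d})$ is
\[
 a*b=\ev_*\gr^!(a\boxtimes b),
\]
see \cite{SS,KV,PS}. The same formula defines the product of $\A^\mu$, and $\A^0=\A^{\Dol}$.

\subsection{The affinized BPS Lie algebra}
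The reduced virtual class $\one_{r,d}\in\HO^{\BM}_*(\FM_{r,d})$ has complex dimension $2(g-1)r^2+1$. On the open substack of Higgs bundles, it is the fundamental class (see the proof of Lemma \ref{lem:vir}).

\begin{theorem}[{\cite[Theorems 1.4--1.6, and the end of \S1.6 for $S=\mathrm{T}^*C$]{DHKSV}}]\label{thm:input}
There is a graded Lie subalgebra $\hn=\bigoplus\hn_{r,d}$ of $\A$ with the following properties.
\begin{enumerate}
 \item The map $\UU(\hn)\to\A$ is injective with dense image, and $\hn_{0,1}=\HO^{\BM}_*(\FM_{0,1})$.
 \item For $r\geq1$, restriction to $\FM^{\sst}_{r,d}$ maps $\hn_{r,d}$ isomorphically onto the affinized BPS cohomology $\BPS_{r,d}\otimes\Q[u]$. It induces isomorphisms of algebras $\UU\bigl(\bigoplus_{d/r=\mu}\hn_{r,d}\bigr)\cong\A^\mu$.
 \item For $r\geq1$, we have $\hn_{r,d}=\{f(\ch\CE)\cap\one_{r,d}\mid f\in\BH\}$.
\end{enumerate}
\end{theorem}

Tautological classes may be defined using either the universal sheaf on $S$ or its direct image on $C$. By Grothendieck--Riemann--Roch, the two definitions give the same ring. By (2), an equality between two elements of $\hn_{r,d}$ can be checked on the semistable locus.

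\subsection{Virtual classes and the scaling action}
All the stacks and maps above are $T$-equivariant. So are the universal sheaves on $C$, since $T$ does not change the underlying sheaf. We take $\hbar$ to be the first Chern class of the character $\mathsf{t}$ by which $T$ acts on Higgs fields. Let $\FM^\circ$ be the open substack of nonzero Higgs sheaves that are either vector bundles or of length one.

\begin{lemma}\label{lem:vir}
The $T$-equivariant virtual class of $\FM^\circ$ is $\hbar\,[\FM^\circ]$.
\end{lemma}
\begin{proof}
The stack of underlying sheaves of a given class is exhausted by open substacks $U/\mathrm{GL}_N$, where $U$ is smooth and the centre acts trivially. Over such a substack, the derived Higgs stack is the quotient by $\mathrm{GL}_N$ of the derived zero locus of the moment map $\mathrm{T}^*U\to\mathfrak{gl}_N^*\otimes\mathsf{t}$. The central component of this map vanishes identically, and contributes the factor $\hbar$. The other $N^2-1$ equations define the reduced class, and they cut out a subscheme of the expected dimension. For vector bundles, this holds because the stack of Higgs bundles has dimension $2(g-1)r^2+1$ when $g\geq2$ \cite[\S2]{BD}. In length one, take $U=C$ and $N=1$.
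\end{proof}

\begin{lemma}\label{lem:free}
The $\Q[\hbar]$-module $\HO^{\BM,T}_*(\FM^{\sst}_{r,d})$ is free, and its quotient by $\hbar$ is $\HO^{\BM}_*(\FM^{\sst}_{r,d})$.
\end{lemma}
\begin{proof}
The mixed Hodge structure on $\HO^{\BM}_*(\FM^{\sst}_{r,d})$ is pure \cite{Dav24}. So the spectral sequence of the fibration $\FM^{\sst}_{r,d}/T\to\mathrm{B}T$ degenerates.
\end{proof}

An exact sequence is determined by either of its two arrows. Thus the derived stack of exact sequences is open in the total space of $\RHom(F,E)$, and also in that of $\RHom(E,Q)$. The map $(F,E)$, resp. $(Q,E)$, is therefore quasi-smooth wherever $\Ext^2(F,E)$, resp. $\Ext^2(E,Q)$, vanishes. The next lemma allows us to compute Hall products with these maps in place of $\gr$.

\begin{lemma}\label{lem:swap}
Let $\FE$ be the derived stack of exact sequences whose terms have fixed classes and whose middle term is a semistable Higgs bundle. Assume that $F$ and $Q$ always lie in $\FM^\circ$. Let $\pi$ be one of the maps $(F,E)$ and $(Q,E)$, and assume that it is quasi-smooth. Then, for any $\Phi\in\HO^*_T(\FE)$,
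\[
 \ev_*\bigl(\Phi\cap\gr^![\FM^\circ\times\FM^\circ]\bigr)=\ev_*\bigl(\Phi\cap\pi^![\FM^\circ\times\FM^\circ]\bigr)
\]
in equivariant Borel--Moore homology.
\end{lemma}
\begin{proof}
Virtual pullbacks are functorial \cite{Kha}. By Lemma \ref{lem:vir}, both sides therefore become $\ev_*(\Phi\cap[\FE]^{\mathrm{vir}})$ after multiplication by $\hbar^2$. We conclude by Lemma \ref{lem:free}.
\end{proof}

\section{Hecke operators}\label{s:hecke}

In this section, we describe the action of torsion sheaves on $\hn_+$. We give full proofs, since the exact constants matter in \S\ref{s:degrees}.

\subsection{Operators on the ring of tautological classes}
Let $\widetilde\BH=\BH[p(\omega),p(t)]$. The two new generators have degree zero, and weights $0$ and $1$. Under \eqref{eq:subst}, they give the rank and the degree of a sheaf. We set $p(\gamma)=0$ for $\gamma\in\HO^{\leq1}(C)$, so that $p(\phi)$ is defined for all $\phi\in\HO^*(C)[t]$. A prime denotes $d/dt$. We use the following notation.
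\begin{itemize}
 \item $L_\phi$ is the derivation $p(\psi)\mapsto p(\phi\psi')$ of $\widetilde\BH$. In particular, $\sw\coloneqq L_t$ is the weight operator. We put $\partial\coloneqq L_1$.
 \item $\tau_\lambda$, for $\lambda\in\Q$, is the automorphism $p(\psi)\mapsto p(\psi-\lambda\omega\psi')$. Thus $(\tau_\lambda f)(c)=f(\ee^{-\lambda\omega}c)$.
 \item $q\colon\HO^*(C)[t]\to\widetilde\BH$ is the linear map which vanishes on $\HO^{>0}(C)[t]$ and satisfies
 \[
  q(t^n)=(g-1)\sum_{a+b=n-1}p(t^a\omega)\,p(t^b\omega).
 \]
\end{itemize}
For $m\in\Q$, let $\sigma_m\colon\widetilde\BH\to\HO^*(C)[t]\otimes\widetilde\BH$ be the algebra morphism $p(\psi)\mapsto1\otimes p(\psi)-m\psi'\otimes1$. Let $\Gamma_m$ be the linear map $\phi\otimes f\mapsto(p(\phi)+mq(\phi))f$. We define operators on $\widetilde\BH$ by
\[
 D_m(\phi)f\coloneqq\Gamma_m\bigl((\phi\otimes1)\,\sigma_m(f)\bigr).
\]
For fixed $\phi$ and $f$, this is a polynomial in $m$.

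\begin{lemma}\label{lem:ops}
These operators have the following properties.
\begin{enumerate}
 \item $D_m(\phi)1=p(\phi)+mq(\phi)$ and $[p(\psi),D_m(\phi)]=mD_m(\psi'\phi)$.
 \item $D_m(\phi)=p(\phi)+m\bigl(q(\phi)-L_\phi\bigr)+O(m^2)$.
 \item $\tau_\lambda D_m(\phi)\tau_{-\lambda}=D_m(\phi-\lambda\omega\phi')$.
 \item $[D_m(\phi),D_n(\psi)]=D_{m+n}(n\phi'\psi-m\phi\psi')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Points (1) and (2) follow from the definition. For fixed $m$, the two identities in (1) determine the operators $D_m(\phi)$. The substitution $\phi\mapsto\phi-\lambda\omega\phi'=\phi(t-\lambda\omega)$ is a ring automorphism commuting with $d/dt$. The element $q(\phi)$ is unchanged by this substitution and by $\tau_\lambda$. This gives (3).

For (4), we first check that
\begin{equation}\label{eq:cocycle}
 L_\phi q(\psi)-L_\psi q(\phi)=q(\phi\psi'-\phi'\psi).
\end{equation}
Only the components of $\phi,\psi$ in $\Q[t]$ matter. It suffices to check the identity after substituting $p(t^a\omega)=\sum_ix_i^a$, for any number of variables $x_i$. Then $L_\phi=\sum_i\phi(x_i)\partial_{x_i}$ and
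\[
 q(\phi)=(g-1)\Bigl(\sum_i\phi'(x_i)+\sum_{i\neq j}L_\phi\log(x_i-x_j)\Bigr).
\]
The first sum satisfies \eqref{eq:cocycle} because $\phi\psi''-\phi''\psi=(\phi\psi'-\phi'\psi)'$. The second does because $[L_\phi,L_\psi]=L_{\phi\psi'-\phi'\psi}$.

Let $X(\phi,\psi)$ be the difference of the two sides of (4). Since $\omega^2=0$, we have
\[
 D_m(\phi)D_n(\psi)1=\bigl(p(\phi)+mq(\phi)\bigr)\bigl(p(\psi)+nq(\psi)\bigr)-m\,p(\phi\psi')-m^2q(\phi\psi')-mn\,L_\phi q(\psi).
\]
Together with \eqref{eq:cocycle}, this gives $X(\phi,\psi)1=0$. By (1),
\[
 [p(\chi),X(\phi,\psi)]=mX(\chi'\phi,\psi)+nX(\phi,\chi'\psi).
\]
By induction on the number of factors, every $X(\phi,\psi)$ kills every monomial.
\end{proof}

\subsection{The action of torsion sheaves}
We have $\FM_{0,1}=S\times\mathrm{B}\C^*$. Let $\xi$ be the first Chern class of the line bundle with fibre $\HO^0(Q)$ at $Q$. For $\phi\in\HO^*(C)[t]$, we let
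\[
 \epsilon(\phi)\coloneqq\phi(\xi+\kappa/2)\cap[\FM_{0,1}]\in\hn_{0,1}.
\]

\begin{proposition}\label{prop:hecke}
For each integer $m\geq1$ and each $\phi$, there is a derivation $\mathbf{D}_m(\phi)$ of the Lie algebra $\hn_+$ such that, for all $f\in\widetilde\BH$,
\[
 \mathbf{D}_m(\phi)\bigl(f(\ch\CE)\cap\one_{r,d}\bigr)=(D_m(\phi)f)(\ch\CE)\cap\one_{r,d+m}.
\]
For $m=1$, it is the bracket with $\epsilon(\phi)$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:ops}(4), $[D_1(\phi),D_m(1)]=mD_{m+1}(\phi')$. Every polynomial is a derivative, so it suffices to treat $m=1$. We may restrict to $\FU=\FM^{\sst}_{r,d+1}$. A bundle has no torsion subsheaf, so only the product with $\epsilon(\phi)$ on the left contributes to the commutator.

Let $\FE$ be the stack of sequences with $E\in\FU$ and $Q$ of length one. If $Q$ is supported at a point $y\in S$ above $x\in C$, and $\theta$ is the Higgs field of $E$, then $\RHom(E,Q)$ is the two-term complex
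\[
 E_x^\vee\otimes Q\longrightarrow E_x^\vee\otimes Q\otimes K_x,\qquad\ell\longmapsto\ell\theta-y\ell.
\]
So Lemma \ref{lem:swap} applies with $\pi=(Q,E)$. We apply it and then set $\hbar=0$. The class $\pi^![\FM_{0,1}\times\FU]$ is the localised Euler class of the section $\ell\theta-y\ell$ of $\CE^\vee\otimes K(1)$ on $\mathbf{P}(\CE^\vee)\times_CS$. The map $y\mapsto y\ell$ identifies the fibres of $S\to C$ with those of the subbundle $K\subset\CE^\vee\otimes K(1)$. We can therefore eliminate $y$. The class becomes the localised Euler class of a section of $\CE^\vee\otimes K(1)/K$ on the projective bundle $\mathbf{P}(\CE^\vee)$ over $\FU\times C$, and $\xi=c_1(\CO(1))$.

Let $a_1,\dots,a_r$ be the Chern roots of $\CE$. The pushforward of $\phi(\xi+\kappa/2)$ to $\FU$ is the cap product of $[\FU]$ with
\begin{align*}
 \int_C\sum_i\phi(a_i+\tfrac\kappa2)\prod_{j\neq i}\frac{a_i-a_j+\kappa}{a_i-a_j}
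 &=\int_C\Bigl(\sum_i\phi(a_i)+\frac\kappa2\sum_i\phi'(a_i)+\frac\kappa2\sum_{i\neq j}\frac{\phi(a_i)-\phi(a_j)}{a_i-a_j}\Bigr)\\
 &=\bigl(p(\phi)+q(\phi)\bigr)(\ch\CE).
\end{align*}
This is the map $\Gamma_1$. By Grothendieck--Riemann--Roch, $\ch Q=\Delta_*\ee^{\xi+\kappa/2}$, where $\Delta$ is the graph of the support of $Q$. Hence $p(\psi)(\ch Q)=\psi'(\xi+\kappa/2)$. It follows that $f(\ch F)=f(\ch E-\ch Q)$ is $\sigma_1(f)$ evaluated at $t=\xi+\kappa/2$. The projection formula concludes the proof.
\end{proof}

\subsection{Tautological relations}
Fix $r\geq1$, and identify $\BH$ with $\widetilde\BH/(p(\omega)-r,\,p(t))$. By Lemma \ref{lem:ops}(1), $D_m(\phi)$ commutes with $p(\omega)$ and satisfies $D_m(\phi)p(t)=(p(t)-m)D_m(\phi)$. Therefore
\[
 \sD^r_m(\phi)\coloneqq\tau_{-m/r}D_m(\phi)
\]
descends to an operator on $\BH$. By Proposition \ref{prop:hecke} and Lemma \ref{lem:ops}(3),
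\begin{equation}\label{eq:normalised}
 \mathbf{D}_m(\phi)\gen{f}_{r,d}=\bigl\langle\sD^r_m\bigl(\phi+\tfrac dr\omega\phi'\bigr)f\bigr\rangle_{r,d+m}\qquad(m\geq1).
\end{equation}
Each degree of $\BH$ is finite dimensional, and on it $\sD^r_m(\phi)$ is a polynomial in $m$. We have $\tau_{-m/r}=1+\frac mrL_\omega+O(m^2)$, $L_\omega p(t)=p(\omega)$ and $q(t)=(g-1)p(\omega)^2$. So Lemma \ref{lem:ops}(2) gives
\begin{align}
 \sD^r_m(\omega)&=r+O(m^2),\label{eq:expomega}\\
 \sD^r_m(t)&=m\bigl(1+(g-1)r^2-\sw\bigr)+O(m^2),\label{eq:expt}\\
 \sD^r_m(1)&=-m\,\partial+m^2\,\sF_r+O(m^3).\label{eq:expone}
\end{align}
The last line defines the operator $\sF_r$.

\begin{lemma}\label{lem:unip}
The operators $A^r_m\coloneqq\sD^r_m(\omega)$ commute with each other and preserve the degree. In each degree, $A^r_m-r$ is nilpotent.
\end{lemma}
\begin{proof}
They commute by Lemma \ref{lem:ops}(3) and (4). Applied to a monomial, $D_m(\omega)$ is a sum over subsets of the factors. It replaces the chosen factors $p(\psi_1),\dots,p(\psi_k)$ by $(-m)^kp(\omega\psi_1'\cdots\psi_k')$. This preserves the degree and lowers the weight by $k$, and the empty subset contributes multiplication by $r$. The operator $\tau_\lambda-1$ also preserves the degree and lowers the weight. Thus $A^r_m-r$ strictly lowers the weight.
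\end{proof}

\begin{proposition}\label{prop:ideal}
The kernel $I_{r,d}\subset\BH$ of $f\mapsto\gen{f}_{r,d}$ does not depend on $d$, and $\BH/I_{r,d}=R_r$. It is preserved by $\sD^r_m(\phi)$ for all $m\in\Q$ and all $\phi$. In particular, it is homogeneous for the weight.
\end{proposition}
\begin{proof}
The kernel can be computed on $\FM^{\sst}_{r,d}$. Tensoring with a line bundle of degree one shows that $I_{r,d+r}=I_{r,d}$. Work in a fixed degree, and let $U=A^r_1/r$, which is unipotent. By \eqref{eq:normalised}, $UI_{r,d}\subset I_{r,d+1}$. So $U^r$ preserves $I_{r,d}$. Then so does $U=\exp(\frac1r\log U^r)$, and therefore
\[
 I_{r,d}=UI_{r,d}\subset I_{r,d+1}.
\]
By periodicity, all these inclusions are equalities. For $d=-1$, the stack $\FM^{\sst}_{r,d}$ is smooth, and the quotient is $R_r$ by Poincar\'e duality.

By \eqref{eq:normalised} with $d=0$, the operator $\sD^r_m(\phi)$ preserves the kernel for all integers $m\geq1$. Hence so do its coefficients as a polynomial in $m$. By \eqref{eq:expt}, so does $\sw$.
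\end{proof}

For $d$ prime to $r$, the independence of $d$ was known from \cite{dCMSZ}.

\section{Dependence of the bracket on the degrees}\label{s:degrees}

Fix $r,s\geq1$, and let $c=2(g-1)rs-1$. By Theorem \ref{thm:input}(3) and Proposition \ref{prop:ideal}, there are unique linear maps $B(d,e)\colon R_r\otimes R_s\to R_{r+s}$ such that
\[
 \bigl[\gen{f}_{r,d},\gen{h}_{s,e}\bigr]=\gen{B(d,e)(f\otimes h)}_{r+s,d+e}.
\]
By a count of virtual dimensions, each $B(d,e)$ raises the cohomological degree by $2c$.

Let $\phi$ be even, and write $\sD^{r,d}_m=\sD^r_m(\phi+\frac dr\omega\phi')$. By \eqref{eq:normalised}, the Leibniz rule for $\mathbf{D}_m(\phi)$ reads
\begin{equation}\label{eq:leibniz}
 \sD^{r+s,d+e}_m\circ B(d,e)=B(d+m,e)\circ(\sD^{r,d}_m\otimes1)+B(d,e+m)\circ(1\otimes\sD^{s,e}_m),
\end{equation}
for all $d,e\in\Z$ and all integers $m\geq1$.

\begin{theorem}\label{thm:poly}
There are linear maps $B_k\colon R_r\otimes R_s\to R_{r+s}$, $k\geq0$, almost all zero in each cohomological degree, such that
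\[
 B(d,e)=\sum_{k\geq0}\Bigl(\frac dr-\frac es\Bigr)^kB_k .
\]
The map $B_k$ is homogeneous for the weight, and raises it by $c-k$.
\end{theorem}
\begin{proof}
Fix a cohomological degree $i$. We regard $B$ as a function from $\Z^2$ to the finite dimensional space $W=\Hom\bigl((R_r\otimes R_s)^i,R_{r+s}^{i+2c}\bigr)$.

\emph{Step 1: $B$ is a polynomial.} On functions $\Z^2\to W$, let $X$ and $Y$ be the shifts $d\mapsto d+1$ and $e\mapsto e+1$. For $m=1,2$, let $a_m$ and $b_m$ be precomposition with $A^r_m\otimes1$ and $1\otimes A^s_m$, and let $c_m$ be postcomposition with $A^{r+s}_m$. By Lemma \ref{lem:unip}, these eight operators generate a commutative algebra, in which $a_m-r$, $b_m-s$ and $c_m-(r+s)$ are nilpotent. Let $J$ be the annihilator of $B$ in this algebra.

For $\phi=\omega$, the identity \eqref{eq:leibniz} says that $a_mX^m+b_mY^m-c_m\in J$. Modulo the radical $\sqrt J$, we therefore have
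\[
 rX+sY=r+s,\qquad rX^2+sY^2=r+s.
\]
These equations give $r(X-1)+s(Y-1)=0$ and $r(X-1)^2+s(Y-1)^2=0$, and so $r(r+s)(X-1)^2=0$. Hence $X-1$ and $Y-1$ lie in $\sqrt J$. A function on $\Z^2$ that is killed by powers of $X-1$ and of $Y-1$ is a polynomial.

It follows that, for any $\phi$, both sides of \eqref{eq:leibniz} are polynomials in $(d,e,m)$. They agree on $\Z^2\times\Z_{\geq1}$, so \eqref{eq:leibniz} is an identity of polynomials. We may thus compare coefficients of $m$.

\emph{Step 2: $B$ depends only on $\nu=d/r-e/s$.} Take $\phi=\omega$. By \eqref{eq:expomega}, the coefficient of $m$ in \eqref{eq:leibniz} gives $r\,\partial_dB+s\,\partial_eB=0$. So we can write $B=\sum_k\nu^kB_k$.

\emph{Step 3: homogeneity.} Take $\phi=t$. By \eqref{eq:expomega} and \eqref{eq:expt},
\[
 \sD^{r,d}_m=d+m\bigl(1+(g-1)r^2-\sw\bigr)+O(m^2).
\]
We also write $\sw$ for the total weight on $R_r\otimes R_s$. The coefficient of $m$ in \eqref{eq:leibniz} gives
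\[
 \bigl(1+(g-1)(r+s)^2-\sw\bigr)\circ B=d\,\partial_dB+e\,\partial_eB+B\circ\bigl(2+(g-1)(r^2+s^2)-\sw\bigr).
\]
Since $d\,\partial_d+e\,\partial_e$ multiplies $\nu^k$ by $k$, this means that $\sw B_k-B_k\sw=(c-k)B_k$.
\end{proof}

\section{Structure of the affinized BPS Lie algebra}

By Theorem \ref{thm:poly}, it remains to compute $B(d,e)$ for one pair with $d/r\neq e/s$. In this section, we compute $B(0,-1)$.

\subsection{Higgs bundles of degree $-1$}

\begin{lemma}\label{lem:stab}
Let $E$ be a semistable Higgs bundle of class $(r+s,-1)$, with $r,s\geq1$.
\begin{enumerate}
 \item $E$ has no Higgs subsheaf of class $(r,0)$.
 \item If $F\subset E$ has class $(s,-1)$, then $F$ and $E/F$ are semistable Higgs bundles.
 \item If $F$ is semistable of class $(s,-1)$, then every nonzero morphism $F\to E$ is injective, and $\Ext^2(F,E)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
A Higgs sheaf of degree $-1$ is semistable if and only if all its nonzero Higgs subsheaves have negative degree. This gives (1), and the semistability of $F$ in (2). A Higgs subsheaf of $E/F$ of positive degree would have a preimage of nonnegative degree in $E$. So $E/F$ is torsion-free and semistable.

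In (3), a nonzero kernel would have negative degree. The image would then be a nonzero Higgs subsheaf of $E$ of nonnegative degree, which is impossible. Finally, $\Ext^2(F,E)$ is dual to $\Hom(E,F)$, which vanishes because $-1/(r+s)>-1/s$.
\end{proof}

On $\FM^{\sst}_{s,-1}$, scalar automorphisms act on the line bundles $\det F_x$ (for $x\in C$) and $\det\mathrm{R}\Gamma(F)$ with the coprime weights $s$ and $-1+s(1-g)$. Both line bundles are $T$-equivariant. Hence the decomposition $\FM^{\sst}_{s,-1}=\CM_s\times\mathrm{B}\C^*$ and the universal bundle $\CF$ can be chosen $T$-equivariantly.

\subsection{The residue formula}

\begin{proposition}\label{prop:res}
The integral in \eqref{eq:res} lies in $\HO^*_T(\FM^{\sst}_{r+s,-1})$, and $B(0,-1)(f\otimes h)=\{f,h\}_{r,s}$.
\end{proposition}
\begin{proof}
We restrict the bracket to the smooth stack $\FU=\FM^{\sst}_{r+s,-1}$. By Lemma \ref{lem:stab}(1), only the product $\gen{f}_{r,0}*\gen{h}_{s,-1}$ contributes. Let $\FE$ be the stack of sequences with $E\in\FU$ and $F$ of class $(s,-1)$. By Lemma \ref{lem:stab}(2) and (3), Lemma \ref{lem:swap} applies with $\pi=(F,E)$. Moreover, $\FE$ is the stack of \emph{all} nonzero morphisms $F\to E$ with $F\in\FM^{\sst}_{s,-1}$ and $E\in\FU$.

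On $\CM_s\times\FU$, represent $\RHom(\CF,\CE)$ by an equivariant complex of vector bundles $V^0\to V^1$. Dividing by the scalar automorphisms of $F$ identifies $\FE$ with the zero locus of a section of $V^1(1)$ on $\mathbf{P}(V^0)$. The pullback by $\pi^!$ of the fundamental class is the localised Euler class $\zeta$ of this section. The universal subobject is $\CF\otimes\CO(-1)$. So, with $\xi=c_1(\CO(1))$, the product is the specialisation at $\hbar=0$ of $\ev_*(\Phi(\xi)\cap\zeta)$, where
\[
 \Phi(\xi)=f\bigl(\ch\CE-\ee^{-\xi}\ch\CF\bigr)\,h\bigl(\ee^{\omega/s-\xi}\ch\CF\bigr).
\]

For a perfect complex $V$, write $\eu_\xi(V)=\sum_ic_i(V)\xi^{\operatorname{rk}V-i}$. Let $\rho\colon\FE\to\CM_s\times\FU$ be the projection. The pushforward formula for a projective bundle gives
\begin{equation}\label{eq:porteous}
 \rho_*(\Phi(\xi)\cap\zeta)=\Res\,\Phi(\xi)\,\frac{\eu_\xi(V^1)}{\eu_\xi(V^0)}.
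\end{equation}

We claim that the fraction is $\Omega(\xi)$. Let $\mathcal W=\CF^\vee\otimes\CE$. In equivariant K-theory,
\[
 V^0-V^1=\mathrm{R}\Gamma(C,\mathcal W)-\mathrm{R}\Gamma(C,\mathcal W\otimes K)\otimes\mathsf{t}.
\]
We have $\partial_\xi\log\eu_\xi(V)=\sum_k(-1)^kk!\ch_k(V)\xi^{-k-1}$. So Grothendieck--Riemann--Roch gives
\begin{align*}
 \partial_\xi\log\eu_\xi\bigl(\mathrm{R}\Gamma(C,\mathcal W)\bigr)&=\Lambda(\xi)-(g-1)\,\partial_\xi\log P_0(\xi),\\
 \partial_\xi\log\eu_\xi\bigl(\mathrm{R}\Gamma(C,\mathcal W\otimes K)\bigr)&=\Lambda(\xi)+(g-1)\,\partial_\xi\log P_0(\xi).
\end{align*}
Tensoring with $\mathsf{t}$ replaces $\xi$ by $\xi+\hbar$. Thus the fraction in \eqref{eq:porteous} and the series \eqref{eq:Omega} have the same logarithmic derivative. Both have leading coefficient $1$, which proves the claim.

It remains to see that $\ev_*=\int^T_{\CM_s}\circ\,\rho_*$ after inverting $\hbar$. The maps $\ev$ and $\rho$ are proper. Each of $\FE$, $\CM_s\times\FU$ and $\FU$ is, classically, the product of $\mathrm{B}\C^*$ with a quasi-projective $T$-scheme. By the localisation theorem, it suffices to consider classes pushed forward from the fixed locus of $\FE$. This locus maps to $\CM_s^T\times\FU$, and for classes pushed forward from there, $\int^T_{\CM_s}$ is the proper pushforward. The identity follows. By Lemma \ref{lem:free}, inverting $\hbar$ loses no information on $\FU$.
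\end{proof}

\begin{theorem}\label{thm:main}
The maps $f\mapsto\gen{f}_{r,d}$ induce isomorphisms $R_r\cong\hn_{r,d}$. The components $\{f,h\}^{(k)}_{r,s}$ vanish for $k<0$, and \eqref{eq:main} holds.
\end{theorem}
\begin{proof}
The first statement follows from Theorem \ref{thm:input}(3) and Proposition \ref{prop:ideal}. By Proposition \ref{prop:res} and Theorem \ref{thm:poly},
\[
 \{f,h\}_{r,s}=\sum_{k\geq0}s^{-k}B_k(f\otimes h).
\]
For homogeneous $f$ and $h$, the $k$th term has weight $w(f)+w(h)+c-k$. So $B_k(f\otimes h)=s^k\{f,h\}^{(k)}_{r,s}$. Substituting this in Theorem \ref{thm:poly} gives \eqref{eq:main}.
\end{proof}

\subsection{Brackets with rank one classes}
Let $s=1$. Let $\mathcal J=\mathrm{Pic}^{-1}(C)$, and let $\CF$ be the Poincar\'e bundle that is trivial along $\mathcal J\times\{x\}$ for some $x\in C$. We keep the notation $\Phi(\xi)$ from the proof of Proposition \ref{prop:res}.

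\begin{proposition}\label{prop:rankone}
In ordinary cohomology,
\[
 \{f,h\}_{r,1}=\frac1{g!}\int_{\mathcal J}\Res\,\Phi(\xi)\,P_0(\xi)^{2g-2}\Lambda(\xi)^g.
\]
In particular, let $a_1,\dots,a_{r+1}$ be the Chern roots of $\CE_x$, so that $p(t^n\omega)=\sum_ia_i^n$. Then, for all $d$ and $e$,
\begin{equation}\label{eq:rankone}
 \bigl[\gen{1}_{r,d},\gen{u^k}_{1,e}\bigr]=\Bigl\langle\Res\,(-\xi)^k\prod_i(\xi+a_i)^{2g-2}\Bigl(\sum_i\frac1{(\xi+a_i)^2}\Bigr)^g\Bigr\rangle_{r+1,d+e}.
\end{equation}
\end{proposition}
\begin{proof}
Since $\CM_1=\mathcal J\times\HO^0(K)$, we have $\int^T_{\CM_1}=\hbar^{-g}\int_{\mathcal J}$. Let $P=P_0+P_1+P_2$ be the K\"unneth decomposition along $C$. Then $\Lambda=\int_C\bigl(P_2/P_0-P_1^2/(2P_0^2)\bigr)$, so $P_0^2\Lambda$ is a polynomial in $\xi$. Expanding in the explicit occurrences of $\hbar$ in \eqref{eq:Omega}, we get
\[
 \Omega(\xi-\hbar/2)=P_0^{2g-2}\exp\Bigl(\hbar\Lambda+\sum_{j\geq2}\hbar^j\lambda_j\Bigr).
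\]
Here $\lambda_j$ is a multiple of $\partial_\xi^j\log P_0$ for $j$ even, and of $\partial_\xi^{j-1}\Lambda$ for $j$ odd. In both cases, $P_0^{2j-2}\lambda_j$ is a polynomial. So the coefficient of $\hbar^j$ in $\Omega(\xi-\hbar/2)$ is a polynomial in $\xi$ for $j<g$. For $j=g$, it is $P_0^{2g-2}\Lambda^g/g!$ plus a polynomial. The residue kills polynomials and is invariant under translations of $\xi$. This proves the first formula.

We have $c_1(\CF)=-\omega+\eta$ with $\eta\in\HO^1(\mathcal J)\otimes\HO^1(C)$ and $\eta^2=-2\Theta\omega$, where $\Theta$ is the theta class. So $\Lambda$ has no component in $\HO^{>2}(\mathcal J)$, and its component in $\HO^2(\mathcal J)$ is
\[
 -\Theta\,\partial_\xi^2\log P_0=\Theta\sum_i(\xi+a_i)^{-2}.
\]
For $f=1$ and $h=u^k$, we have $\Phi=(-\xi)^k$. Since $\int_{\mathcal J}\Theta^g=g!$, the class $\{1,u^k\}_{r,1}$ is the residue in \eqref{eq:rankone}. It is homogeneous of weight $k+2(g-1)r-1$, so only the first term of \eqref{eq:main} occurs.
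\end{proof}

Take $r=1$, and let $\beta=(a_1-a_2)^2$. Translate $\xi$ so that $a_1=-a_2=a$. Apart from $(-\xi)^k$, the series in \eqref{eq:rankone} becomes $2^g(\xi^2+a^2)^g/(\xi^2-a^2)^2$. It is even, so its residue is zero. Its product with $\xi$ has residue $2^gg(2a^2)^{g-1}=2g\beta^{g-1}$. Hence
\begin{equation}\label{eq:newstead}
 \bigl[\gen{1}_{1,d},\gen{1}_{1,e}\bigr]=0,\qquad\bigl[\gen{u}_{1,d},\gen{1}_{1,e}\bigr]=2g\,\gen{\beta^{g-1}}_{2,d+e}.
\end{equation}

\section{Nonabelian Hodge isomorphisms}

\subsection{Tautological classes}
The Betti and de Rham stacks also carry universal bundles, topological in the Betti case. So $\BH$ acts on $\A^{\Betti}$ and $\A^{\dR}$. The following lemma is proved for the class $u$ in \cite[Theorem 7.6]{Hen}, and the argument is the same in general.

\begin{lemma}\label{lem:naht}
The isomorphisms of algebras $\A^{\Betti}\cong\A^{\dR}\cong\A^{\Dol}$ of \cite[Corollary 1.9]{Hen} are $\BH$-linear.
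\end{lemma}
\begin{proof}
The first one is induced by the Riemann--Hilbert correspondence, which identifies the universal bundles topologically. For the second one, let $\mathcal K$ be the direct image on the affine line of the dualising complex of the stack of semistable $\lambda$-connections. It is constant by \cite[Proposition 6.14]{Hen}, and the isomorphism is the resulting identification of its costalks at $0$ and $1$. The universal bundle is defined on the whole stack of $\lambda$-connections. So each homogeneous $f\in\BH$ defines a morphism $\mathcal K\to\mathcal K[\deg f]$, which induces the action of $f$ on the costalks. On cohomology sheaves it is a morphism of constant sheaves, and so it commutes with the identification.
\end{proof}

\subsection{Structure of the Betti CoHA}
We write $\gen{f}_r$ for the image of $\gen{f}_{r,0}$ in any of the three algebras.

\begin{theorem}\label{thm:betti}
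\begin{enumerate}
 \item The algebras $\A^{\Betti}$, $\A^{\dR}$ and $\A^{\Dol}$ are presented by the generators $\gen{f}_r$, linear in $f\in R_r$, and the relations \eqref{eq:presentation}.
 \item The operator $\nabla=\frac1r\,\partial\otimes1-\frac1s\,1\otimes\partial$ on $R_r\otimes R_s$ is surjective, and
 \begin{equation}\label{eq:recursion}
  (k+1)\,B_{k+1}\circ\nabla=B_k\circ(\sF_r\otimes1+1\otimes\sF_s)-\sF_{r+s}\circ B_k.
 \end{equation}
 Consequently, the algebra $\A^{\Betti}$ with its $\BH$-action determines the Lie algebra $\hn_+$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{thm:input}(2), $\A^{\Dol}$ is the enveloping algebra of $\bigoplus_{r\geq1}\hn_{r,0}$. So (1) is Theorem \ref{thm:main} for $d=e=0$, transported by NAHT.

The operator $\nabla$ is a locally nilpotent derivation with $\nabla(u\otimes1)=1$, so it is surjective. Write $B(\nu)=\sum_k\nu^kB_k$. For $\phi=1$, the polynomial identity \eqref{eq:leibniz} reads
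\[
 \sD^{r+s}_m(1)\circ B(\nu)=B(\nu+\tfrac mr)\circ(\sD^r_m(1)\otimes1)+B(\nu-\tfrac ms)\circ(1\otimes\sD^s_m(1)).
\]
By \eqref{eq:expone}, the coefficient of $m^2\nu^k$ is \eqref{eq:recursion}.

The class $\gen{1}_r$ spans the top Borel--Moore homology of the Betti stack of rank $r$, because $\FM^{\sst}_{r,0}$ is irreducible. By Lemma \ref{lem:naht}, $R_r$ is the quotient of $\BH$ by the annihilator of this class, and $B_0$ is given by the commutator of $\A^{\Betti}$. The operators $\partial$ and $\sF_r$ are induced by explicit operators on $\BH$. So \eqref{eq:recursion} recovers all the $B_k$ from these data. Since the recursion is linear, rescaling the classes $\gen{1}_r$ yields an isomorphic Lie algebra.
\end{proof}

\begin{corollary}\label{cor:notcurrent}
As an algebra graded by rank and cohomological degree, $\A^{\Betti}$ is not isomorphic to the enveloping algebra of the current algebra $\BPS\otimes\Q[u]$, that is, of this space with its $u$-linear bracket.
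\end{corollary}
\begin{proof}
Let $v$ span the lowest degree in rank one. In the current algebra, $v$ commutes with $vu$, which has rank one and degree $\deg v+2$. In the CoHA, $v=\gen{1}_1$, and the elements of that rank and degree are the classes $\gen{xu+y}_1$, where $x\in\Q$ and $y$ is quadratic in the $p(t\gamma)$, $\gamma\in\HO^1(C)$. Suppose that such a class commutes with $v$. As $u$ and $y$ have different weights, $\gen{xu}_1$ and $\gen{y}_1$ both commute with $v$.

The class $\beta^{g-1}$ is nonzero on the moduli space of stable bundles of rank two and odd degree \cite{Tha}, hence in $R_2$. So $x=0$ by \eqref{eq:newstead}. The classes $v$ and $\gen{y}_1$ come from the cohomology of the rank one moduli space, which generates a free Lie algebra \cite{DHS}. So $\gen{y}_1=0$.
\end{proof}

\section{$\chi$-independence phenomena}

By Theorem \ref{thm:input}(2), $\A(r,d)$ is the enveloping algebra of $\bigoplus_{l\geq1}\hn_{lr,ld}$. It is therefore the subspace $\Sym\bigl(\bigoplus_{l\geq1}\BPS_{lr,ld}\otimes\Q[u]\bigr)$ of $\A^{d/r}$ considered in \cite[Conjecture 8.4]{Hen}. We let $f\in\BH$ act on $\A^\mu$ through the normalised class $f(\ee^{-\mu\omega}\ch\CE)$.

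\begin{theorem}\label{thm:chi}
\begin{enumerate}
 \item For $\lambda\in\Q$, the map $\gen{f}_{r,d}\mapsto\gen{f}_{r,d+\lambda r}$ is an automorphism of the Lie algebra $\bigoplus_{r\geq1,\ \lambda r\in\Z,\ d\in\Z}\hn_{r,d}$.
 \item For $r\geq1$ and $d,d'\in\Z$, the maps $\gen{f}_{lr,ld}\mapsto\gen{f}_{lr,ld'}$ extend to an isomorphism of algebras $\A(r,d)\cong\A(r,d')$. It is $\BH$-linear, respects Hodge structures, and sends $\BPS_{lr,ld}$ onto $\BPS_{lr,ld'}$.
 \item If $\gcd(r,d)=1$, then $\A^{d/r}$ is isomorphic to the subalgebra of $\A^{\Betti}$ generated by the classes $\gen{f}_n$ with $r\mid n$.
\end{enumerate}
\end{theorem}
\begin{proof}
The coefficients in \eqref{eq:main} do not change when $(d,e)$ is replaced by $(d+\lambda r,e+\lambda s)$. This proves (1). Taking $\lambda=(d'-d)/r$ and passing to enveloping algebras gives the isomorphism in (2). Point (3) is the case $d'=0$, since $\A(r,d)=\A^{d/r}$ when $\gcd(r,d)=1$.

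The generators of $\BH$ are additive in exact sequences, so they act on $\A^\mu$ by derivations. The isomorphism commutes with them on the generating classes $\gen{f}_{lr,ld}$, hence everywhere. The Hodge structure of $\HO^*(C)$ induces one on $\BH$, for which $f\mapsto\gen{f}_{r,d}$ is a morphism up to a Tate twist depending only on $r$. As the Hall product respects Hodge structures, so does the isomorphism.

Finally, we show that $\BPS_{r,d}$ corresponds to $\ker\partial\subset R_r$, which does not depend on $d$. Pull back along the smooth action map $\mathrm{B}\C^*\times\FM^{\sst}_{r,d}\to\FM^{\sst}_{r,d}$, and take the coefficient of the generator of $\HO^2(\mathrm{B}\C^*)$. This operator sends $\gen{f}_{r,d}$ to $\gen{\partial f}_{r,d}$. It comes from a morphism $\mathscr A\to\mathscr A[-2]$, where $\mathscr A$ is the relative CoHA on the good moduli space. The complex $\mathscr A$ lies in nonnegative perverse degrees, and the BPS sheaf is contained in its zeroth perverse cohomology \cite{DHS}. So the morphism vanishes on the BPS sheaf, and $\BPS_{r,d}\subset\ker\partial$. Since $\partial u=r$, we have $R_r=\ker\partial\otimes\Q[u]$. By Theorem \ref{thm:input}(2), the two spaces have the same graded dimension, so they are equal.
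\end{proof}

\end{document}
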